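\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[Ruled $\beta$-numbers and intrinsic Lipschitz graphs]{Ruled $\beta$-numbers and intrinsic Lipschitz graphs in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
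\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\begin{abstract}
We prove a counterpart, in the first Heisenberg group $\He$, of the David--Semmes characterization of uniform rectifiability by $\beta$-numbers. Vertical planes cannot give such a characterization, and we replace them by Lipschitz families of horizontal lines. Our main result is that intrinsic Lipschitz graphs satisfy the strong geometric lemma with exponent $2$ for the resulting \emph{ruled $\beta$-numbers}. Conversely, a $3$-regular set satisfies this estimate only if it has big pieces of big pieces of intrinsic Lipschitz graphs. The estimate implies the weak geometric lemma of Chousionis, F\"assler and Orponen with the optimal bound $\varepsilon^{-4}$, and the fourth-power estimate of Chousionis, Li and Young.

We also find the optimal exponent in the strong geometric lemma for vertical $\beta$-numbers on intrinsic Lipschitz graphs of every codimension $k \leq n$ in $\He^{n}$. It is $2$ for $k < n$, and $4$ for $k = n$.
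\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Lipschitz graph in $\R^{n}$ is close to a plane at most places and scales. The precise form of this statement, which goes back to J. Dorronsoro \cite{Do} and P. Jones \cite{J}, is the \emph{strong geometric lemma}: the squares of the $\beta$-numbers satisfy a Carleson condition. G. David and S. Semmes \cite{DS1,DS2} showed that this estimate loses no information. An Ahlfors--David regular set satisfies it if and only if it has a corona decomposition by Lipschitz graphs, that is, if and only if it is \emph{uniformly rectifiable}.

In the Heisenberg group $\He = \He^{1}$, the model surfaces are the \emph{intrinsic Lipschitz graphs} of B. Franchi, R. Serapioni and F. Serra Cassano \cite{FSS}. Their quantitative study was started by V. Chousionis, K. F\"assler and T. Orponen \cite{CFO}. To describe what is known, let $\beta_{\nu}(p,r)$ be the \emph{vertical $\beta$-number} of a set $E$: the scale-invariant $L^{\nu}$-distance of $E \cap B(p,r)$ from the best vertical plane. If $E$ is $N$-regular, we say that a function $f \geq 0$ on $E \times (0,\infty)$ is \emph{Carleson} if
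\begin{displaymath}
\int_{0}^{R}\int_{E \cap B(p,R)} f(q,r)\,d\calH^{N}(q)\,\frac{dr}{r} \leq CR^{N}, \qquad p \in E,\ R > 0.
\end{displaymath}
The main theorem of \cite{CFO} is the \emph{weak geometric lemma} (WGL): on an intrinsic Lipschitz graph in $\He$, the indicator of $\{\beta_{\infty} > \varepsilon\}$ is Carleson for every $\varepsilon > 0$. Its proof, by compactness, gives no rate in $\varepsilon$. Later, Chousionis, S. Li and R. Young proved that $\beta_{\nu}^{4}$ is Carleson for $\nu \leq 4$ \cite{CLY3}, and that the power $4$ cannot be lowered \cite{CLY2}. For graphs of codimension one in $\He^{n}$, $n \geq 2$, they obtained the power $2$ \cite{CLY1}.

Although its exponent is sharp, the fourth-power estimate has no converse. Indeed, no power of the vertical $\beta$-numbers can play the Euclidean role in $\He$: the powers below $4$ fail for graphs, and the powers above $2$ admit sets which are not uniformly rectifiable (Remark \ref{r:sharp}). In this paper we prove a stronger estimate, which does have a converse.

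The idea is to enlarge the class of approximating sets. A vertical plane is a stack of horizontal lines, all with the same projection to the $(x,y)$-plane. We allow the position and direction of the projection to be Lipschitz functions of the height. The scale-invariant $L^{2}$-distance of $E \cap B(p,r)$ from the best such \emph{ruled surface} is the \emph{ruled $\beta$-number} $\gamma_{E}(p,r)$, see Definition \ref{d:ruled}. We say that $E$ satisfies the \emph{ruled geometric lemma} (RGL) if $\gamma_{E}^{2}$ is Carleson. Here is the main result.

\begin{thm}\label{main}
An intrinsic $L$-Lipschitz graph in $\He$ satisfies the RGL, with a constant depending only on $L$.
\end{thm}

Our second result shows that Theorem \ref{main} contains the earlier geometric lemmas in $\He$, and that it is as strong as a geometric lemma can be.

\begin{thm}\label{main2}
For a $3$-regular set $E \subset \He$, the following are equivalent.
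\begin{itemize}
\item[(a)] $E$ satisfies the RGL.
\item[(b)] $E$ has a corona decomposition by intrinsic Lipschitz graphs.
\item[(c)] $E$ has big pieces of sets with big pieces of intrinsic Lipschitz graphs.
\end{itemize}
These conditions imply that $\beta_{\infty}^{4}$ is Carleson. In particular, $E$ satisfies the WGL with constant $C\varepsilon^{-4}$.
\end{thm}

By \cite{CLY2}, the power $\varepsilon^{-4}$ cannot be improved, even for graphs. Together with \cite[Theorems 1.2 and 1.3]{CFO}, Theorem \ref{main2} also shows that a $3$-regular set has big pieces of intrinsic Lipschitz graphs if and only if it satisfies the RGL and has big vertical projections.

Finally, we turn to graphs of codimension $k \leq n$ in $\He^{n}$. These are differentiable almost everywhere by a theorem of D. Vittone \cite{V}. The lack of quantitative results in higher codimension was pointed out in \cite{CLY3}.

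\begin{thm}\label{main3}
Let $1 \leq k \leq n$ and $N = 2n + 2 - k$. Set $m = 2$ if $k < n$, and $m = 4$ if $k = n$. On an intrinsic $L$-Lipschitz graph of codimension $k$ in $\He^{n}$, the function $\beta_{\nu}^{m}$ is Carleson for every $\nu \in [1,\infty]$ with
\begin{equation}\label{range}
\frac{1}{\nu} > \frac{1}{m} - \frac{1}{N},
\end{equation}
with a constant depending only on $n,\nu,L$. This fails for every smaller power than $m$, even when $\nu = 1$.
\end{thm}

We do not treat the endpoint of \eqref{range}, and we prove no converse to Theorem \ref{main3}. M. Cao \cite{C} has recently shown that, in codimensions $k \leq n$, the Carleson condition for $\beta_{2}^{2}$ is equivalent to the $L^{2}$-boundedness of the Heisenberg Riesz transform. Theorem \ref{main3} verifies this condition for all intrinsic Lipschitz graphs with $k < n$.

Ruled approximation has two precedents. The constant gradient $\beta$-numbers of \cite{CFO} use surfaces whose rulings all have the same direction, and a weak geometric lemma is proved for them there. A. Naor and Young \cite[Remark 7.6]{NY} observed that the planes in their \emph{foliated corona decomposition} can be glued into ruled surfaces. Our proof of Theorem \ref{main} rests on that decomposition, as does \cite{CLY3}. For the converse, we use the stopping time scheme of \cite{DS1}. The main new ingredient there is Proposition \ref{p:reverse}, which bounds the intrinsic gradient in $L^{2}$ by the ruled $\beta$-numbers. The implication (b) $\Rightarrow$ (c) is a general theorem from \cite{BHHLN}. For characterizations of (c) in codimension one in $\He^{n}$, $n \geq 2$, see \cite{CD}. For sets of dimension at most $n$, see \cite{FPZ,CFZ}.

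Section \ref{s:prelim} contains the definitions and some lemmas on ruled surfaces. In Section \ref{s:suff} we derive the consequences of the RGL. Theorems \ref{main} and \ref{main2} are proved in Section \ref{s:RGL}, and Theorem \ref{main3} in Section \ref{s:high}.

\section{Preliminaries}\label{s:prelim}

\subsection{The Heisenberg group and intrinsic graphs}
The group $\He$ is $\C \times \R$ with the product $(z,t)\cdot(z',t') = (z + z',t + t' + \tfrac{1}{2}\operatorname{Im}(\bar{z}z'))$ and the metric $d(p,q) = \|q^{-1}\cdot p\|$, where $\|(z,t)\| = \max\{|z|,|t|^{1/2}\}$. Balls are closed. Left translations and rotations about the $t$-axis are isometries, and $\delta_{r}(z,t) = (rz,r^{2}t)$ multiplies distances by $r$. We mostly use the coordinates $[x,y,t] := (iy,t)\cdot(x,0)$, and write $p = [x_{p},y_{p},t_{p}]$. Then
\begin{displaymath}
[x,y,t]\cdot[x',y',t'] = [x + x',y + y',t + t' + xy'],
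\end{displaymath}
and the horizontal gradient $\nabla_{H}$ consists of $X = \partial_{x}$ and $Y = \partial_{y} + x\partial_{t}$.

A \emph{vertical plane} is the product of an affine line in $\C$ with $\R$. The distance from $(z,t)$ to the plane is the Euclidean distance from $z$ to the line. The \emph{slope} of the plane $\{x = a + by\}$ is $|b|$.

\begin{definition}[Intrinsic Lipschitz graphs]
A function $\phi \colon \R^{2} \to \R$ is \emph{intrinsic $L$-Lipschitz} if
\begin{equation}\label{iLip}
|\phi(y',t') - \phi(y,t)| \leq L\max\{|y' - y|,\,|t' - t - \phi(y,t)(y' - y)|^{1/2}\}.
\end{equation}
Its graph $\Gamma$ is the image of $\Phi(y,t) := [\phi(y,t),y,t]$. An \emph{intrinsic $L$-Lipschitz graph} is a rotation of such a set.
\end{definition}

A closed set $E$ is \emph{$N$-regular} if $\calH^{N}(E \cap B(p,r)) \sim r^{N}$ for $p \in E$ and $r > 0$. Thus our regular sets are unbounded. As in \cite{BHHLN}, a bounded set $E$ is handled by adjoining a vertical plane at distance $10\diam E$. Integrals over $E$ are taken with respect to $\calH^{N}$, and implicit constants may depend on $L$ and on the regularity and Carleson constants in the hypotheses. The graph $\Gamma$ is $3$-regular, and $\calH^{3}|_{\Gamma}$ is comparable to the image of Lebesgue measure under $\Phi$, see \cite{FS}.

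For $p \in \Gamma$ and $r > 0$, let
\begin{displaymath}
T_{p,r}(y,t) := (y_{p} + ry,\ t_{p} + rx_{p}y + r^{2}t), \qquad V(p,r) := T_{p,r}([-1,1]^{2}).
\end{displaymath}
Then $\Gamma \cap B(p,r/2) \subset \Phi(V(p,r)) \subset B(p,C_{L}r)$. The set $\delta_{1/r}(p^{-1}\cdot\Gamma)$ is the graph of $(\phi\circ T_{p,r} - x_{p})/r$, which is again intrinsic $L$-Lipschitz. Passing to this function is called \emph{normalizing at $(p,r)$}. The \emph{intrinsic gradient} is the distribution
\begin{displaymath}
g := \partial_{y}\phi + \tfrac{1}{2}\partial_{t}(\phi^{2}).
\end{displaymath}
It is a function with $|g| \leq L$ (see \cite[Proposition 4.7]{CMPS} and \cite[Section 4.2]{CFO}), and normalizing replaces it by $g \circ T_{p,r}$.

For a $3$-regular set $E$, $p \in E$ and $1 \leq \nu \leq \infty$, the vertical $\beta$-number is
\begin{displaymath}
\beta_{\nu}(p,r) := \inf_{\Pi}\Big(\frac{1}{r^{3}}\int_{E \cap B(p,r)}\Big(\frac{\dist(q,\Pi)}{r}\Big)^{\nu}dq\Big)^{1/\nu},
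\end{displaymath}
where $\Pi$ ranges over vertical planes, and the mean is a supremum if $\nu = \infty$.

\begin{lemma}\label{l:planes}
Let $E$ be $3$-regular, $p \in E$, and let $\Pi,\Pi'$ be vertical planes. If the mean of $\dist(\cdot,\Pi) + \dist(\cdot,\Pi')$ over $E \cap B(p,r)$ is at most $\varepsilon r$, then $\angle(\Pi,\Pi') \lesssim \varepsilon$, and $|\dist(\cdot,\Pi) - \dist(\cdot,\Pi')| \lesssim \varepsilon r$ on $B(p,r)$.
\end{lemma}

\begin{proof}
Half of $E \cap B(p,r)$, in measure, is within $2\varepsilon r$ of both planes. A subset of $B(p,r)$ whose projection to $\C$ has diameter at most $\delta r$ is covered by $\lesssim \delta^{-2}$ balls of radius $\delta r$, so it meets $E$ in measure $\lesssim \delta r^{3}$. Hence the lines in $\C$ defining $\Pi$ and $\Pi'$ both pass within $2\varepsilon r$ of two points in the projection of $B(p,r)$ whose distance is $\gtrsim r$. Both claims follow.
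\end{proof}

\subsection{David cubes and corona decompositions}
A regular set $E$ has a system $\Delta$ of \emph{David cubes}, see \cite[Section 3]{CFO}. These form nested partitions of $E$, one for each side length $\ell(Q) \in 2^{\mathbb{Z}}$. They satisfy $\diam Q \leq \ell(Q)$ and $E \cap B(p_{Q},c_{0}\ell(Q)) \subset Q$ for some $p_{Q} \in Q$ and a constant $c_{0} \in (0,1)$. A family of cubes \emph{packs} if its members inside any $Q_{0} \in \Delta$ have total measure $\lesssim \calH^{3}(Q_{0})$. A \emph{tree} is a family $\calT \subset \Delta$ with a largest cube $Q(\calT)$, which contains all cubes between any of its members and $Q(\calT)$, and contains either all or none of the children of each member.

\begin{definition}[Corona decomposition]
A $3$-regular set $E$ has a \emph{corona decomposition by intrinsic Lipschitz graphs} if there is $L$ such that the following holds for all $K_{0} > 1$ and $\delta > 0$. The system $\Delta$ can be partitioned into a family of bad cubes and a family of trees, so that the bad cubes and the cubes $Q(\calT)$ pack, and each tree $\calT$ has an intrinsic $L$-Lipschitz graph $\Gamma_{\calT}$ with
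\begin{equation}\label{corona}
\dist(q,\Gamma_{\calT}) \leq \delta\ell(Q), \qquad Q \in \calT,\ q \in E \cap B(p_{Q},K_{0}\ell(Q)).
\end{equation}
\end{definition}

\begin{definition}[Big pieces]
A $3$-regular set $E$ has \emph{big pieces} of sets with a given property if there is $\theta > 0$ such that, for all $p \in E$ and $R > 0$, some $3$-regular set $E'$ with that property satisfies $\calH^{3}(E \cap E' \cap B(p,R)) \geq \theta R^{3}$. All the constants of the sets $E'$ are required to be uniform.
\end{definition}

\subsection{Ruled surfaces}
Every horizontal line has the form
\begin{displaymath}
\mathsf{l}(\theta,\rho,\tau) := \{(i\rho e^{i\theta},\tau)\cdot(se^{i\theta},0) : s \in \R\}, \qquad \theta,\rho,\tau \in \R.
\end{displaymath}
If this line meets $B(0,r)$, then $|\rho| \leq r$ and $|\tau| \leq 2r^{2}$.

\begin{definition}[Ruled $\beta$-numbers]\label{d:ruled}
Let $\calR(p,r)$ be the family of sets
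\begin{displaymath}
\Sigma = p\cdot\bigcup_{\tau \in \R}\mathsf{l}(\theta(\tau),\rho(\tau),\tau), \qquad \Lip(\theta) \leq r^{-2}, \quad \Lip(\rho) \leq r^{-1}.
\end{displaymath}
The line with $\tau = 0$ is the \emph{central line} of $\Sigma$. For a $3$-regular set $E$ and $p \in E$,
\begin{displaymath}
\gamma_{E}(p,r) := \inf_{\Sigma \in \calR(p,r)}\Big(\frac{1}{r^{3}}\int_{E \cap B(p,r)}\Big(\frac{\dist(q,\Sigma)}{r}\Big)^{2}dq\Big)^{1/2}.
\end{displaymath}
\end{definition}

These numbers are invariant under translations, rotations and dilations. They are upper semicontinuous in $(p,r)$, and the infimum is attained by the Arzel\`a--Ascoli theorem. Constant $\theta$ and $\rho$ give the vertical planes, so $\gamma_{E} \leq \beta_{2} \lesssim 1$. Note also that $\calR(p,R) \subset \calR(p,r)$ for $r \leq R$.

We need to describe ruled surfaces as graphs. A horizontal line not parallel to the $x$-axis can be written as $\{[P'(y),y,P(y)] : y \in \R\}$, where $P$ is a polynomial of degree at most $2$. Its \emph{slope} is $|P''|$. We often use the elementary bound
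\begin{equation}\label{markov}
|I|\sup_{I}|P'| + |I|^{2}|P''| \lesssim \sup_{I}|P|
\end{equation}
for such polynomials and intervals $I$.

\begin{definition}[Ruled functions]
Let $0 < \kappa \leq 1/2$. A \emph{$\kappa$-foliation} over an interval $I$ is a family $(P_{\tau})_{\tau \in \R}$ of polynomials of degree at most $2$, called \emph{leaves}, such that
\begin{displaymath}
|P_{\tau} - P_{\tau'} - (\tau - \tau')| \leq \kappa|\tau - \tau'| \quad \text{on } I.
\end{displaymath}
The associated \emph{ruled function} $\psi$ and its \emph{gradient} $b$ are defined on $I \times \R$ by $\psi(y,P_{\tau}(y)) := P_{\tau}'(y)$ and $b(y,P_{\tau}(y)) := P_{\tau}''$.
\end{definition}

The map $(y,\tau) \mapsto (y,P_{\tau}(y))$ is a locally bi-Lipschitz homeomorphism of $I \times \R$, with Jacobian in $[1/2,3/2]$. By \eqref{markov}, the functions $\psi$ and $b$ are locally Lipschitz, and almost everywhere
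\begin{equation}\label{ruledPDE}
\partial_{y}\psi + \psi\partial_{t}\psi = b, \quad \partial_{y}b + \psi\partial_{t}b = 0, \quad |\partial_{t}\psi| \lesssim |I|^{-1}, \quad |\partial_{t}b| \lesssim |I|^{-2}.
\end{equation}
Normalizing takes $\kappa$-foliations to $\kappa$-foliations.

\begin{lemma}\label{l:ruled}
There is an absolute constant $K \geq 2$ such that the following hold for $p \in \He$, $r > 0$ and $I = [y_{p} - r,y_{p} + r]$.
\begin{itemize}
\item[(i)] If $\Sigma \in \calR(p,Kr)$ and $d(p,q) \leq r$, then there is $\Sigma' \in \calR(q,r)$ with $\dist(\cdot,\Sigma') \leq 4\min\{r,\dist(\cdot,\Sigma)\}$ on $B(q,r)$.
\item[(ii)] If the central line of $\Sigma \in \calR(p,Kr)$ has slope at most $1$, then there is a ruled function $\psi$ over $I$ with $|b| \leq 2$, $|\psi - x_{p}| \lesssim r$, and
\begin{displaymath} |x - \psi(y,t)| \lesssim \dist([x,y,t],\Sigma), \qquad [x,y,t] \in B(p,r). \end{displaymath}
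\item[(iii)] For every $M$ there is $\kappa > 0$ with the following property. The lines of a $\kappa$-foliation over $I$ which meet $B(p,r)$ and have slope at most $M$ all lie in one $\Sigma \in \calR(p,r)$, and $\Sigma$ meets $B(p,r)$.
\item[(iv)] If $\Sigma \in \calR(p,R)$ and $r \leq R$, then some vertical plane $\Pi$ parallel to the central line satisfies $\dist(\cdot,\Pi) \lesssim r^{2}/R + \dist(\cdot,\Sigma)$ on $B(p,r)$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume that $p = 0$ and $r = 1$. We use three systems of coordinates for horizontal lines: the triple $(\theta,\rho,\tau)$, the same triple for the line translated by $q^{-1}$, and $(P'',P'(0),P(0))$. In each system, the first two coordinates $u$ describe the projection of the line to $\C$, and a vertical translation by $h$ adds $h$ to the third. So the transition maps have the form
\begin{displaymath} (u,\tau) \mapsto (\tilde{u},\tilde{\tau}) = (f_{1}(u),\tau + f_{2}(u)), \end{displaymath}
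with $f_{1},f_{2}$ smooth. These functions are $C$-Lipschitz if we only consider lines meeting $B(0,4)$ and, when the third system is involved, let $\theta$ range over a compact interval on which $|\cot\theta|$ is bounded by a given constant. Suppose that the increments within a family of such lines satisfy $|\Delta u| \leq \lambda|\Delta\tau|$, with $\lambda \leq 1/(2C)$. Then $|\Delta\tilde{\tau}| \geq |\Delta\tau|/2$, so $|\Delta\tilde{u}| \leq 2C\lambda|\Delta\tilde{\tau}|$. Thus the components of $\tilde{u}$ are $2C\lambda$-Lipschitz functions of $\tilde{\tau}$. They extend to $\R$ with the same Lipschitz constant and the same bounds.

For (i), apply this to the lines of $\Sigma$ meeting $B(q,3)$, with $\lambda \lesssim 1/K$. We get $\Sigma' \in \calR(q,1)$ containing $\Sigma \cap B(q,3)$. If there are no such lines, let $\Sigma'$ be a vertical plane through $q$. On $B(q,1)$ we have $\dist(\cdot,\Sigma') \leq 4$, and $\dist(\cdot,\Sigma') \leq \dist(\cdot,\Sigma)$ wherever the latter is less than $2$.

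For (ii), the lines of $\Sigma$ meeting $B(0,2)$ have $|\theta - \theta(0)| \leq 8/K^{2}$, hence $|P''| \leq 2$ and $|P'(0)| \leq 6$. For large $K$, they are therefore leaves of a $\tfrac{1}{2}$-foliation over $[-2,2]$ with the same bounds. (If there are none, take $\psi = 0$.) By \eqref{ruledPDE}, the function $x - \psi(y,t)$ is bounded and Lipschitz on $B(0,2)$ for the Euclidean metric, hence also for $d$. It vanishes on $\Sigma \cap B(0,2)$, and (ii) follows.

For (iii), pass from the third system to the first, with $\theta \in (0,\pi)$. Here $\lambda \lesssim \kappa$ by \eqref{markov}. If the family is empty, take a vertical plane through $0$.

For (iv), the lines meeting $B(0,3)$ have $|\theta - \theta(0)| + |\rho - \rho(0)| \lesssim 1/R$. So $\Sigma \cap B(0,3)$ is within $C/R$ of the vertical plane containing the central line. This plane works if $\Sigma$ meets $B(0,3)$. Otherwise, take the parallel plane through $0$.
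\end{proof}

By the definition and (i),
\begin{equation}\label{monotone}
\begin{aligned}
\gamma_{E}(p,r) &\leq (R/r)^{5/2}\gamma_{E}(p,R) && \text{if } r \leq R,\\
\gamma_{E}(q,r) &\lesssim \gamma_{E}(p,Kr) && \text{if } d(p,q) \leq r.
\end{aligned}
\end{equation}
This lets us pass freely between integrals of $\gamma_{E}^{2}$ and the corresponding sums over nets or cubes. The next lemma compares two sets.

\begin{lemma}\label{l:transfer}
Let $E,E'$ be $3$-regular, $p \in E$, $p' \in E'$ and $d(p,p') \leq 2r$. Then
\begin{displaymath}
\gamma_{E}(p,r)^{2} \lesssim \gamma_{E'}(p',2Kr)^{2} + r^{-5}\int_{E \cap B(p,r)}\dist(q,E')^{2}\,dq.
\end{displaymath}
\end{lemma}

\begin{proof}
Let $\Sigma$ be optimal for $\gamma_{E'}(p',2Kr)$, and let $f := \min\{r,\dist(\cdot,\Sigma)\}$. By Lemma \ref{l:ruled}(i), $r^{5}\gamma_{E}(p,r)^{2} \lesssim \int_{E \cap B(p,r)}f^{2}$. The points with $f \leq 100\dist(\cdot,E')$ give the second term. Cover the other points by balls $5B_{i}$, where the balls $B_{i} = B(q_{i},f(q_{i})/20)$ are disjoint and centered at such points. Then $f \sim f(q_{i})$ on $5B_{i}$, and $\calH^{3}(E \cap 5B_{i}) \lesssim \calH^{3}(E' \cap B_{i})$. So these points contribute $\lesssim \int_{E' \cap B(p,2r)}f^{2}$.
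\end{proof}

\section{A sufficient condition for a corona decomposition}\label{s:suff}

In this section we prove the following part of Theorem \ref{main2}.

\begin{thm}\label{t:suff}
If a $3$-regular set $E \subset \He$ satisfies the RGL, then $\beta_{\infty}^{4}$ is Carleson, and $E$ has a corona decomposition by intrinsic Lipschitz graphs.
\end{thm}

The first claim allows us to organize most cubes into trees, along which $E$ is flat and its approximating planes turn by at most a fixed angle. The difficulty is to show that few trees stop because of turning. The analytic part of the proof shows that a smooth graph cannot turn unless the square sum of its ruled $\beta$-numbers is large. The geometric part applies this to a graph built from the tree.

\subsection{From ruled to vertical $\beta$-numbers}
The next lemma is a form of the Sobolev embedding. It uses only regularity, and we state it for $N$-regular sets, with $r^{-N}$ in the definition of $\beta_{\nu}$, for use in Section \ref{s:high}.

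\begin{lemma}\label{l:sum}
Let $E$ be $N$-regular and $m \geq 1$. Assume that $\vartheta^{m}$ is Carleson, and that $\vartheta(p,r) \lesssim \vartheta(q,Cr)$ whenever $d(p,q) \leq 2r$. Assume also that for every $(p,r)$ there is a vertical plane $\Pi$ with
\begin{equation}\label{chain}
\frac{\dist(q,\Pi)}{r} \lesssim \vartheta(p,r) + \sum_{i \geq 0}2^{-i}\vartheta(q,2^{-i}r), \qquad q \in E \cap B(p,r).
\end{equation}
Then $\beta_{\nu}^{m}$ is Carleson for all $\nu$ satisfying \eqref{range}.
\end{lemma}

\begin{proof}
We may assume that $\nu \geq m$. Let $s = 2^{-i}r$, and cover $E \cap B(p,r)$ by boundedly overlapping balls of radius $s$ centered on this set. The supremum of $\vartheta(\cdot,s)^{m}$ on each ball is dominated by the mean of $\vartheta(\cdot,Cs)^{m}$ there. Since $\ell^{m} \subset \ell^{\nu}$,
\begin{displaymath}
\Big(r^{-N}\int_{E \cap B(p,r)}\vartheta(\cdot,s)^{\nu}\Big)^{\frac{1}{\nu}} \lesssim 2^{iN(\frac{1}{m} - \frac{1}{\nu})}\Big(r^{-N}\int_{E \cap B(p,2r)}\vartheta(\cdot,Cs)^{m}\Big)^{\frac{1}{m}}.
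\end{displaymath}
Let $\lambda := 1 - N(1/m - 1/\nu) > 0$. By \eqref{chain} and the inequalities of Minkowski and H\"older,
\begin{displaymath}
\beta_{\nu}(p,r)^{m} \lesssim \vartheta(p,r)^{m} + \sum_{i \geq 0}2^{-i\lambda}r^{-N}\int_{E \cap B(p,2r)}\vartheta(\cdot,C2^{-i}r)^{m}.
\end{displaymath}
Now integrate in $(p,r)$ and use Fubini's theorem.
\end{proof}

\begin{proposition}\label{p:four}
If a $3$-regular set $E$ satisfies the RGL, then $\beta_{\infty}^{4}$ is Carleson.
\end{proposition}

\begin{proof}
We first treat $\beta_{1}$. By scaling, it suffices to consider a ball $B$ of radius $1$. For $j \geq 0$, let $\calN_{j}$ be a maximal $2^{-j}$-separated subset of $E \cap B$. For $p \in \calN_{j}$, let $\Sigma_{p,j}$ be optimal for $\gamma_{E}(p,K2^{-j})$, and set
\begin{displaymath}
f_{j} := \sum_{p \in \calN_{j}}2^{j}\dist(\cdot,\Sigma_{p,j})\mathbf{1}_{B(p,2^{1-j})}.
\end{displaymath}
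The RGL gives $\sum_{j}\|f_{j}\|_{L^{2}(E)}^{2} \lesssim 1$. Fix $q \in E \cap B$ and $i \geq j$, and pick $p \in \calN_{j}$ with $d(p,q) \leq 2^{-j}$. Apply Lemma \ref{l:ruled}(i) to $\Sigma_{p,j}$, and then (iv) to the resulting surface in $\calR(q,2^{-j})$. We obtain
\begin{equation}\label{interpolate}
\beta_{1}(q,2^{-i}) \leq C_{0}2^{j-i} + C_{0}2^{i-j}\mathcal{M}f_{j}(q),
\end{equation}
where $\mathcal{M}$ is the Hardy--Littlewood maximal operator on $E$. We may assume that $\beta_{1} \leq 4C_{0}$. If $\beta_{1}(q,2^{-i}) \neq 0$, this number lies in $(2C_{0}2^{-l},4C_{0}2^{-l}]$ for some $l \geq 0$. The indices $i$ with $l > i$ contribute $\lesssim 1$ to the sum below. If $l \leq i$, then \eqref{interpolate} with $j = i - l$ gives $\mathcal{M}f_{j}(q) > 4^{-l}$. Hence
\begin{displaymath}
\sum_{i \geq 0}\beta_{1}(q,2^{-i})^{4} \lesssim 1 + \sum_{j,l \geq 0}16^{-l}\mathbf{1}_{\{\mathcal{M}f_{j}(q) > 4^{-l}\}} \lesssim 1 + \sum_{j \geq 0}\mathcal{M}f_{j}(q)^{2}.
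\end{displaymath}
Since $\mathcal{M}$ is bounded on $L^{2}(E)$, it follows that $\beta_{1}^{4}$ is Carleson.

Now let $\vartheta(p,r) := \beta_{1}(p,2r)$, with optimal plane $\Pi_{p,r}$. For $q \in E \cap B(p,r)$ and $s > 0$, Lemma \ref{l:planes} gives
\begin{align*}
\dist(q,\Pi_{p,r}) &\leq \dist(q,\Pi_{q,r}) + Cr(\vartheta(p,r) + \vartheta(q,r)),\\
\dist(q,\Pi_{q,s}) &\leq \dist(q,\Pi_{q,s/2}) + Cs\vartheta(q,s).
\end{align*}
Since $\dist(q,\Pi_{q,s}) \lesssim s$, iteration yields \eqref{chain}. Apply Lemma \ref{l:sum} with $N = 3$, $m = 4$ and $\nu = \infty$.
\end{proof}

\subsection{The analytic part}

\begin{proposition}\label{p:reverse}
For every $L$ there are $\varepsilon_{0},C > 0$ with the following property. Let $\phi$ be smooth and intrinsic $L$-Lipschitz, with graph $\Gamma$ and intrinsic gradient $g$. Assume that for all $p \in \Gamma$ and $r > 0$, the set $\Gamma \cap B(p,r)$ is within $\varepsilon_{0}r$ of a vertical plane of slope at most $1/2$. Then, for $p_{0} \in \Gamma$ and $R > 0$,
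\begin{displaymath}
\int_{V(p_{0},R)}g^{2} \lesssim_{L} \frac{1}{R^{2}}\int_{V(p_{0},CR)}|\phi - x_{p_{0}}|^{2} + \int_{0}^{CR}\int_{\Gamma \cap B(p_{0},CR)}\gamma_{\Gamma}(p,r)^{2}\,dp\,\frac{dr}{r}.
\end{displaymath}
\end{proposition}

We will follow the quantity $\int(g - b)^{2}$ through the scales, where $b$ is the gradient of a ruled approximation. The key point is that a change of approximation alters it by an amount which is \emph{quadratic} in the errors. Write $V_{s} := [-s,s] \times [-s^{2},s^{2}]$.

\begin{lemma}\label{l:quadratic}
Let $\phi$ be smooth with intrinsic gradient $g$. Let $\psi,\tilde{\psi}$ be ruled functions over $[-4,4]$ with gradients $b,\tilde{b}$, and let $\chi$ be smooth and supported in $V_{3}$. If $\phi,\psi,\tilde{\psi},\chi$ and $\nabla\chi$ are bounded by $A$ on $V_{4}$, then
\begin{displaymath}
\Big|\int\chi\,[(g - b)^{2} - (g - \tilde{b})^{2}]\Big| \lesssim_{A} \int_{V_{4}}|\phi - \psi|^{2} + |\phi - \tilde{\psi}|^{2}.
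\end{displaymath}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{slopes}
\int_{V_{3}}|b - \tilde{b}|^{2} \lesssim_{A} \int_{V_{4}}|\psi - \tilde{\psi}|^{2}.
\end{equation}
Let $P,\tilde{P}$ be the leaves through $(y_{0},t_{0}) \in V_{3}$. Their graphs stay in $V_{4}$ over $J = [y_{0} - c,y_{0} + c]$, for some $c = c(A) > 0$. By \eqref{ruledPDE},
\begin{displaymath}
|(P - \tilde{P})'(y)| \leq |\psi - \tilde{\psi}|(y,P(y)) + C|(P - \tilde{P})(y)|.
\end{displaymath}
Since $P(y_{0}) = \tilde{P}(y_{0})$, the bound \eqref{markov} and Gronwall's inequality give
\begin{displaymath}
|b - \tilde{b}|(y_{0},t_{0}) \lesssim_{A} \sup_{J}|P - \tilde{P}| \lesssim \int_{J}|\psi - \tilde{\psi}|(y,P(y))\,dy.
\end{displaymath}
Square, and integrate in the coordinates $(y_{0},\tau)$ of the first foliation. The Jacobian is comparable to $1$, so \eqref{slopes} follows.

Write $u := \phi - \psi$ and $\tilde{u} := \phi - \tilde{\psi}$. Since
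\begin{displaymath}
(g - b)^{2} - (g - \tilde{b})^{2} = (\tilde{b} - b)(g - b) + (\tilde{b} - b)(g - \tilde{b}),
\end{displaymath}
it suffices by symmetry to treat the first product. By \eqref{ruledPDE}, $g - b = \partial_{y}u + \partial_{t}(\tfrac{1}{2}(\phi + \psi)u)$. Integrating by parts,
\begin{displaymath}
\int\chi(\tilde{b} - b)(g - b) = -\int u\,Z(\chi(\tilde{b} - b)), \qquad Z := \partial_{y} + \tfrac{1}{2}(\phi + \psi)\partial_{t}.
\end{displaymath}
The second equation in \eqref{ruledPDE} gives $Zb = \tfrac{1}{2}u\,\partial_{t}b$ and $Z\tilde{b} = (\tilde{u} - \tfrac{1}{2}u)\,\partial_{t}\tilde{b}$. So the last integrand is $\lesssim_{A} |u|(|b - \tilde{b}| + |u| + |\tilde{u}|)$ in absolute value, and \eqref{slopes} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:reverse}]
Assume that $p_{0} = 0$ and $R = 1$. Fix $\Lambda = \Lambda(L) \geq 4$ so that $V(p',2r) \subset V(p,\Lambda r)$ whenever $p,p' \in \Gamma$ and $V(p,3r)$ meets $V(p',3r)$.

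\emph{Step 1: approximations.} We claim that for $p \in \Gamma$ and $r > 0$ there is a ruled function $\psi$ over $[y_{p} - \Lambda r,y_{p} + \Lambda r]$ with
\begin{equation}\label{approx}
|\psi - x_{p}| \lesssim r \quad \text{and} \quad \int_{V(p,\Lambda r)}|\phi - \psi|^{2} \lesssim r^{5}\gamma_{\Gamma}(p,Cr)^{2}.
\end{equation}
Choose $r' \sim r$ with $r' \geq \Lambda r$ and $\Phi(V(p,\Lambda r)) \subset B(p,r')$. Let $\Sigma$ be optimal for $\gamma := \gamma_{\Gamma}(p,K'r')$, where $K' \geq K$. By Lemmas \ref{l:ruled}(iv) and \ref{l:planes}, the central line of $\Sigma$ makes an angle $\lesssim \varepsilon_{0} + 1/K' + (K')^{5/2}\gamma$ with a vertical plane of slope at most $1/2$. Fix $K'$ large and $\varepsilon_{0}$ small. If $\gamma$ is below a constant depending on $L$, then the central line has slope at most $1$, and Lemma \ref{l:ruled}(ii) gives \eqref{approx}. Otherwise $\psi \equiv x_{p}$ will do.

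\emph{Step 2: partitions of unity.} Fix a smooth $\eta$ with $\mathbf{1}_{V_{2}} \leq \eta \leq \mathbf{1}_{V_{3}}$. For $j \geq 1$, let $\calN_{j}$ be a maximal $2^{-j}$-separated subset of $\Gamma$; we regard these index sets as disjoint. The functions $\eta\circ T_{p,2^{-j}}^{-1}$, $p \in \calN_{j}$, have bounded overlap, and their sum is at least $1$. Dividing by the sum gives a partition of unity $(\chi_{p})_{p \in \calN_{j}}$ on $\R^{2}$.

Fix a large integer $j_{*}$. For $p \in \calN_{j}$ with $1 \leq j < j_{*}$, let $\psi_{p}$ be given by Step 1 with $r = 2^{-j}$. For $p \in \calN_{j_{*}}$, use instead the tangent function $\psi_{p}(y,t) := x_{p} + g(y_{p},t_{p})(y - y_{p})$, which is also ruled. Finally, let $\calN_{0} := \{0\}$, $\chi_{0} := 1$ and $\psi_{0} := 0$. With $b_{p}$ the gradient of $\psi_{p}$, set
\begin{displaymath}
S_{j} := \sum_{p \in \calN_{j}}\int\eta\chi_{p}(g - b_{p})^{2}, \qquad U_{j} := 4^{j}\sum_{p \in \calN_{j},\ \eta\chi_{p} \not\equiv 0}\ \int_{V(p,\Lambda 2^{-j})}|\phi - \psi_{p}|^{2}.
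\end{displaymath}

\emph{Step 3: telescoping.} We have
\begin{displaymath}
S_{j} - S_{j+1} = \sum_{p \in \calN_{j}}\sum_{p' \in \calN_{j+1}}\int\eta\chi_{p}\chi_{p'}[(g - b_{p})^{2} - (g - b_{p'})^{2}].
\end{displaymath}
Each $p$ and each $p'$ occurs in boundedly many non-zero terms. Normalize such a term at $(p',r)$, where $r = 2^{-j-1}$. If $s \geq r$ and $d(q,p') \lesssim s$, the affine map $T_{q,s}^{-1}\circ T_{p',r}$ has bounded derivative. Hence $\eta\chi_{p}\chi_{p'}$ becomes a function supported in $V_{3}$ with bounded gradient. The functions $\phi,\psi_{p},\psi_{p'}$ become bounded on $V_{4}$. Applying Lemma \ref{l:quadratic} and scaling back, we get $|S_{j} - S_{j+1}| \lesssim U_{j} + U_{j+1}$ by the choice of $\Lambda$. Therefore
\begin{displaymath}
\int\eta g^{2} = S_{0} \lesssim U_{0} + \sum_{1 \leq j < j_{*}}U_{j} + U_{j_{*}} + S_{j_{*}}.
\end{displaymath}
Since $\phi$ is smooth, $U_{j_{*}} + S_{j_{*}} \leq C(\phi)4^{-j_{*}}$. The term $U_{0}$ gives the first term in the proposition, and the middle sum is bounded by the second, by \eqref{approx} and \eqref{monotone}. Let $j_{*} \to \infty$.
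\end{proof}

\subsection{The geometric part}
We now finish the proof of Theorem \ref{t:suff}. Fix $K_{0}$ and $\delta$. Let $K_{1} \geq K_{0}$ exceed a large absolute constant, and let $\varepsilon > 0$ be small. Implicit constants are independent of $\varepsilon$, except in packing conditions.

Fix $o \in E$. Declare bad the cubes with $\ell(Q) \geq \max\{1,\dist(o,Q)\}$. There are boundedly many of these in each generation, and they include all large ancestors of any given cube. Any other cube $Q$ is \emph{good} if $E \cap B(p_{Q},K_{1}\ell(Q))$ is within $\varepsilon\ell(Q)$ of a vertical plane $\Pi_{Q}$, and \emph{bad} otherwise. The bad cubes pack by Proposition \ref{p:four}.

Partition the good cubes into trees as follows. Start a tree $\calT$ at a maximal unused good cube. Add the children of $Q \in \calT$ if they are all good and their planes make angles at most $1/10$ with $\Pi_{Q(\calT)}$. A minimal cube $Q$ of $\calT$ with no bad child is called \emph{turning}. By Lemma \ref{l:planes}, it satisfies $\angle(\Pi_{Q},\Pi_{Q(\calT)}) \geq 1/20$.

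\subsubsection{The graph of a tree}
Let $\calT$ be one of the trees, truncated after finitely many generations. We may assume that $\ell(Q(\calT)) = 1$, $p_{Q(\calT)} = 0$, and that $\Pi_{Q(\calT)}$ has slope $0$. Write $\Pi_{Q} = \{x = A_{Q}(y)\}$, so that $|A_{Q}'| \leq 1/5$ for $Q \in \calT$. Define
\begin{displaymath}
D(p) := \min_{Q \in \calT}\,[d(p,p_{Q}) + \ell(Q)], \qquad p \in \He.
\end{displaymath}
This function is positive and $1$-Lipschitz, and $\dist(\cdot,E) \leq D$. For $r \geq D(p)$, let $Q(p,r)$ be the largest cube of $\calT$ with side length at most $r$ containing a fixed minimizing cube. Then $d(p,p_{Q(p,r)}) \leq 2r$ and $\ell(Q(p,r)) \sim \min\{r,1\}$. Write $A_{p,r} := A_{Q(p,r)}$. If $r/4 \leq r' \leq 4r$ and $d(p,p') \leq 4r$, then
\begin{equation}\label{compatible}
|A_{p,r} - A_{p',r'}|(y_{p}) + r|A_{p,r}' - A_{p',r'}'| \lesssim \varepsilon r,
\end{equation}
whenever both functions are defined. Indeed, either both cubes are $Q(\calT)$, or they are nearby cubes of side length $\sim r$, and Lemma \ref{l:planes} applies because $K_{1}$ is large. The same comparison holds between $A_{Q}$ and $A_{p_{Q},\ell(Q)}$ for $Q \in \calT$.

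Take a Whitney partition of unity $(\chi_{i})$ on $\He$ adapted to $D$. Thus the $\chi_{i}$ are smooth, supported in boundedly overlapping balls $B(p_{i},D(p_{i})/10)$, and $|\nabla_{H}^{l}\chi_{i}| \lesssim D(p_{i})^{-l}$ for $l \leq 2$. Set
\begin{displaymath}
G := \sum_{i}\chi_{i}A_{p_{i},D(p_{i})}(y), \qquad F := x - G, \qquad \Gamma := \{F = 0\}.
\end{displaymath}
By \eqref{compatible} and the product rule, for fixed $p$ and $A = A_{p,D(p)}$,
\begin{equation}\label{whitney}
|\nabla_{H}^{l}(G - A)(p)| \lesssim \varepsilon D(p)^{1-l}, \qquad l = 0,1,2.
\end{equation}
If $r \geq D(p)$ and $q \in B(p,r)$, use \eqref{whitney} at $q$ and sum \eqref{compatible} over the dyadic scales between $D(q)$ and $2r$. This gives
\begin{equation}\label{flatG}
|G - A_{p,r}| \lesssim \varepsilon r \quad \text{on } B(p,r), \qquad r \geq D(p).
\end{equation}

By \eqref{whitney}, $XF \geq 1/2$ and $|\nabla_{H}F| \leq 2$. So $\Gamma$ is the graph of a smooth function $\phi$, and $F$ is Lipschitz on $\He$ with an absolute constant. If $p$ and $p\cdot[x,y,t]$ lie on $\Gamma$, then $|x|/2 \leq |F(p\cdot[0,y,t])| \leq C\|[0,y,t]\|$. Thus $\phi$ is intrinsic $L$-Lipschitz with an absolute $L$. Its intrinsic gradient at $p \in \Gamma$ is
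\begin{equation}\label{gradient}
g = -YF/XF = A_{p,D(p)}' + O(\varepsilon).
\end{equation}

If $Q \in \calT$ and $q \in E \cap B(p_{Q},K_{0}\ell(Q))$, then \eqref{compatible} and \eqref{flatG} give
\begin{equation}\label{close}
\dist(q,\Gamma) \leq 2|F(q)| \lesssim_{K_{0}} \varepsilon\ell(Q).
\end{equation}
For small $\varepsilon$, this is \eqref{corona} for the truncated tree. The functions $\phi$ from deeper and deeper truncations are locally bounded and equicontinuous by \eqref{iLip}. A subsequential limit gives \eqref{corona} for the whole tree.

The graph $\Gamma$ is flat: for $p \in \Gamma$ and $r > 0$,
\begin{equation}\label{flat}
\beta_{\infty,\Gamma}(p,r) \lesssim \varepsilon\min\{1,r/D(p)\},
\end{equation}
and this bound is achieved by planes of slope at most $1/2$. For $r \geq cD(p)$, use \eqref{flatG}. For $r < cD(p)$, with $c$ small, join $p$ to points of $B(p,r)$ by horizontal curves of length $\lesssim r$. By \eqref{whitney} with $l = 2$, the function $F$ differs from $XF(p)(x - x_{p}) + YF(p)(y - y_{p})$ by $\lesssim \varepsilon r^{2}/D(p)$ on $B(p,r)$, which proves \eqref{flat}.

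\subsubsection{Packing the trees}

\begin{lemma}\label{l:turning}
Let $\varepsilon$ be small enough. If the turning cubes of a tree $\calT$ cover more than half of $Q(\calT)$ in measure, then
\begin{displaymath}
\calH^{3}(Q(\calT)) \lesssim \sum_{Q \in \calT}\gamma_{E}(p_{Q},C\ell(Q))^{2}\,\calH^{3}(Q).
\end{displaymath}
\end{lemma}

\begin{proof}
Truncate $\calT$ so late that the remaining turning cubes still cover half of $Q(\calT)$, and use the notation above. If $Q$ is turning, every cube of $\calT$ either contains $Q$ or is disjoint from it. Hence $D \sim \ell(Q)$ on $B_{Q} := B(p_{Q},c_{0}\ell(Q)/2)$, and these balls are disjoint. By \eqref{compatible} and \eqref{gradient}, $|g| \geq 1/40$ on $\Gamma \cap B_{Q}$. By \eqref{close}, $\calH^{3}(\Gamma \cap B_{Q}) \gtrsim \ell(Q)^{3}$. So the integral of $g^{2}$ over $\Phi^{-1}(B(0,2))$ is $\gtrsim 1$.

By \eqref{flat}, Proposition \ref{p:reverse} applies; take $p_{0} \in \Gamma \cap B(0,1)$ and $R = 6$. Since $A_{Q(\calT)}$ is constant, its first term is $\lesssim \varepsilon^{2}$ by \eqref{flatG}. The pairs with $r \leq D(p)$ also contribute $\lesssim \varepsilon^{2}$, by \eqref{flat}. Thus
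\begin{equation}\label{lower}
1 \lesssim \varepsilon^{2} + \iint_{\mathcal{A}}\gamma_{\Gamma}(p,r)^{2}\,dp\,\frac{dr}{r},
\end{equation}
where $\mathcal{A} := \{(p,r) : p \in \Gamma \cap B(0,C),\ D(p) < r \leq C\}$.

Fix $(p,r) \in \mathcal{A}$, and write $Q = Q(p,r)$,
\begin{displaymath}
J(p,r) := r^{-4}\int_{\Gamma \cap B(p,2r)}D, \qquad \lambda := \max_{\Gamma \cap B(p,r)}D/r \leq 2.
\end{displaymath}
Since $D$ is $1$-Lipschitz and $\Gamma$ is regular, $J \gtrsim \lambda^{4}$. Therefore $r^{-5}\int_{\Gamma \cap B(p,r)}D^{2} \leq \lambda J \lesssim J^{5/4}$. Lemma \ref{l:transfer} and \eqref{flat} now give
\begin{displaymath}
\gamma_{\Gamma}(p,r)^{2} \lesssim \gamma_{E}(p_{Q},C\ell(Q))^{2} + \min\{\varepsilon^{2},J^{5/4}\} \leq \gamma_{E}(p_{Q},C\ell(Q))^{2} + \varepsilon^{2/5}J.
\end{displaymath}
Each cube $Q \in \calT$ arises from a set of pairs $(p,r)$ of measure $\lesssim \ell(Q)^{3}$. Moreover $D \leq 3r$ on $B(p,2r)$, so
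\begin{displaymath}
\iint_{\mathcal{A}}J\,dp\,\frac{dr}{r} \lesssim \int_{\Gamma \cap B(0,3C)}\int_{D(q)/3}^{\infty}\frac{D(q)}{r^{2}}\,dr\,dq \lesssim 1.
\end{displaymath}
Insert these bounds in \eqref{lower}, and absorb the terms containing $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:suff}]
It remains to show that the cubes $Q(\calT)$ pack. For the trees in Lemma \ref{l:turning}, this follows from the RGL, because the trees are disjoint. For any other tree, half of $Q(\calT)$ is covered by the minimal cubes with a bad child, together with the set of points lying in no minimal cube. The former cubes pack, since the bad cubes do. The latter sets are disjoint for distinct trees.
\end{proof}

\section{The ruled geometric lemma for intrinsic Lipschitz graphs}\label{s:RGL}

\subsection{Foliated corona decompositions}
Let $\phi$ be intrinsic $L$-Lipschitz. A \emph{characteristic} is a solution $c \colon \R \to \R$ of $c'(y) = \phi(y,c(y))$. There is one through every point, and
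\begin{equation}\label{char}
|c(y') - c(y) - c'(y)(y' - y)| \lesssim_{L} |y' - y|^{2},
\end{equation}
see \cite[Lemma 2.7]{NY}. Let $0 < \eta \leq 1/32$. An \emph{$\eta$-rectilinear pseudoquad} with \emph{base} $I$ and \emph{height} $h > 0$ is a set
\begin{displaymath}
\Omega = \{(y,t) : y \in I,\ c(y) \leq t \leq \bar{c}(y)\},
\end{displaymath}
where $c,\bar{c}$ are characteristics, together with a polynomial $P$ of degree at most $2$ such that $|c - (P - h/2)| \leq \eta h$ and $|\bar{c} - (P + h/2)| \leq \eta h$ on the concentric interval $4I$. We use the following part of \cite[Theorem 7.5]{NY}; see also \cite[Section 2.3]{CLY3}.

\begin{thm}[Naor, Young]\label{t:NY}
Every $\eta$-rectilinear pseudoquad $\Omega_{0}$ is the root of an infinite binary tree of $\eta$-rectilinear pseudoquads $\Omega_{v}$, with bases $I_{v}$ and heights $h_{v}$, as follows. Each vertex $v$ is cut either \emph{vertically} or \emph{horizontally}. In the first case, its children are the parts of $\Omega_{v}$ over the two halves of $I_{v}$, and have height $h_{v}$. In the second case, they are the parts of $\Omega_{v}$ above and below a characteristic, and have base $I_{v}$ and height at most $3h_{v}/4$. Moreover,
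\begin{equation}\label{weighted}
\sum_{v \text{ cut vertically}}\frac{h_{v}^{2}}{|I_{v}|^{4}}|\Omega_{v}| \lesssim_{L,\eta} |\Omega_{0}|.
\end{equation}
\end{thm}

We denote the lower characteristic and the polynomial of $\Omega_{v}$ by $c_{v}$ and $P_{v}$. The plan is to interpolate the polynomials over each dyadic interval into a foliation. Consecutive generations of the resulting ruled functions differ by $\lesssim h_{v}/|I_{v}|$ on $\Omega_{v}$, and \eqref{weighted} is precisely the square sum of these differences, divided by the scale.

\begin{proposition}\label{p:strips}
Let $\Omega_{0}$ be an $\eta$-rectilinear pseudoquad with base $I_{0}$, and let $r_{j} := 2^{-j}|I_{0}|$. For $j \geq 0$ there are functions $\psi_{j}$ and $H_{j} \geq 0$ with the following properties. Over each dyadic interval $I \subset I_{0}$ of length $r_{j}$, the function $\psi_{j}$ is the ruled function of a $2\eta$-foliation. Its gradient satisfies $|b_{j}| \leq C_{L}(1 + H_{j})$ a.e.\ on $\Omega_{0}$, with $C_{L}$ independent of $\eta$. Finally,
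\begin{displaymath}
\sum_{j \geq 0}\int_{\Omega_{0}}e_{j}^{2} \lesssim_{L,\eta} |\Omega_{0}|, \qquad \text{where } e_{j} := H_{j} + \frac{|\phi - \psi_{j}|}{r_{j}}.
\end{displaymath}
\end{proposition}

\begin{proof}
\emph{Step 1: stacks.} Let $n_{0} \leq n_{1} \leq \dots$ be large integers, and let $I$ be dyadic of length $r_{j}$. Descend from the root through the vertices whose base contains $I$. Stop at $v$ if $I_{v} = I$ and $v$ is cut vertically, or if $v$ has depth $n_{j}$. Let $\calS(I)$ be the finite set of stopping vertices. The sets $\Omega_{v} \cap (I \times \R)$, $v \in \calS(I)$, are stacked on top of each other and fill $\Omega_{0} \cap (I \times \R)$. If $I'$ is a half of $I$, every vertex of $\calS(I')$ equals or descends from a vertex of $\calS(I)$.

Set $H_{j} := h_{v}/r_{j}^{2}$ on $\Omega_{v} \cap (I \times \R)$ for $v \in \calS(I)$. A stopping vertex of depth $n_{j}$ is preceded by at least $n_{j} - j$ horizontal cuts, so we can choose $n_{j}$ to ensure that $H_{j} \leq 2^{-j}$ for such vertices. Then \eqref{weighted} gives
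\begin{equation}\label{sumH}
\sum_{j}\int_{\Omega_{0}}H_{j}^{2} \lesssim_{L,\eta} |\Omega_{0}|.
\end{equation}

\emph{Step 2: foliations.} Let $v' \in \calS(I)$ lie immediately above $v \in \calS(I)$. They share a characteristic over $I$, so
\begin{displaymath}
|P_{v'} - P_{v} - \tfrac{1}{2}(h_{v} + h_{v'})| \leq \eta(h_{v} + h_{v'}) \quad \text{on } I.
\end{displaymath}
Choose numbers $\tau_{v}$ with $\tau_{v'} - \tau_{v} = \tfrac{1}{2}(h_{v} + h_{v'})$ for all such pairs, and take $P_{v}$ as the leaf with parameter $\tau_{v}$. Interpolate linearly in $\tau$, and continue above and below the stack by vertical translation. This is a $2\eta$-foliation over $I$, and it defines $\psi_{j}$. A point $(y,t) \in \Omega_{v} \cap (I \times \R)$ has $|t - P_{v}(y)| \leq h_{v}$, so the leaf $P$ through it has parameter within $2h_{v}$ of $\tau_{v}$. Hence
\begin{equation}\label{leaf}
|P - c_{v}| \leq 4h_{v} \quad \text{on } I.
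\end{equation}

\emph{Step 3: convergence.} By \eqref{char} and \eqref{leaf}, the polynomial $P$ differs on $I$ from the tangent line of $c_{v}$ at $y$ by $\lesssim_{L} r_{j}^{2}(1 + H_{j})$. So \eqref{markov} gives $|b_{j}| \lesssim_{L} 1 + H_{j}$ and $|P'(y) - c_{v}'(y)| \lesssim_{L} r_{j}(1 + H_{j})$. Also
\begin{displaymath}
|\phi(y,t) - c_{v}'(y)| = |\phi(y,t) - \phi(y,c_{v}(y))| \leq L\sqrt{2h_{v}} \lesssim_{L} r_{j}(1 + H_{j}).
\end{displaymath}
Thus $\psi_{j} \to \phi$ in $L^{2}(\Omega_{0})$, by \eqref{sumH}.

Let $I'$ be the half of $I$ containing $y$. For almost every $(y,t)$, the vertex $v' \in \calS(I')$ with $(y,t) \in \Omega_{v'}$ equals or descends from $v$. Then $h_{v'} \leq h_{v}$, and $|c_{v'} - c_{v}| \leq 2h_{v}$ on $I'$. By \eqref{leaf}, the leaves of generations $j$ and $j + 1$ through $(y,t)$ differ by at most $10h_{v}$ on $I'$. So $|\psi_{j} - \psi_{j+1}| \lesssim r_{j}H_{j}$ by \eqref{markov}, and
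\begin{displaymath}
r_{j}^{-1}\|\phi - \psi_{j}\|_{L^{2}(\Omega_{0})} \lesssim \sum_{i \geq 0}2^{-i}\|H_{j+i}\|_{L^{2}(\Omega_{0})}.
\end{displaymath}
Young's convolution inequality and \eqref{sumH} finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We may assume that $\Gamma$ is the graph of $\phi$, and that $0 \in \Gamma$. Since $\gamma_{\Gamma} \lesssim 1$, it suffices by invariance to show that
\begin{equation}\label{goal}
\int_{0}^{1/2}\int_{\Gamma \cap B(0,1)}\gamma_{\Gamma}(p,r)^{2}\,dp\,\frac{dr}{r} \lesssim_{L} 1.
\end{equation}
Let $M := 2C_{L}$, with $C_{L}$ from Proposition \ref{p:strips}. Let $\kappa$ be given by Lemma \ref{l:ruled}(iii), and set $\eta := \min\{\kappa/2,1/32\}$.

Take characteristics $c_{\pm}$ with $c_{\pm}(0) = \pm t_{0}$, where $t_{0} \geq 1$. Since $|c_{\pm}'(0)| \leq L\sqrt{t_{0}}$, \eqref{char} gives $|c_{\pm} \mp t_{0}| \lesssim_{L} \sqrt{t_{0}}$ on $[-30,30]$. So for large $t_{0} = t_{0}(L)$, they bound $\eta$-rectilinear pseudoquads with bases $[-6,6]$ and $[-2,10]$. Both have area $\lesssim_{L} 1$ and contain $\Phi^{-1}(B(0,2))$. Apply Proposition \ref{p:strips} to both, so that $r_{j} = 12\cdot 2^{-j}$.

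Let $p \in \Gamma \cap B(0,1)$ and $r_{j}/48 < r \leq r_{j}/24$. The endpoints of generation $j$ in one dyadic grid are at distance at least $r_{j}/3$ from those in the other. Hence $[y_{p} - 2r,y_{p} + 2r]$ lies in an interval of generation $j$ of one of the grids, and we use the foliation over that interval. By Lemma \ref{l:ruled}(iii), there is $\Sigma \in \calR(p,2r) \subset \calR(p,r)$, meeting $B(p,2r)$, which contains all lines of the foliation that meet $B(p,2r)$ and have slope at most $M$.

Let $\Phi(y,t) \in B(p,r)$. If $e_{j}(y,t) \leq 1/48$, then $[\psi_{j}(y,t),y,t]$ lies in $B(p,2r)$ and, for almost every such $(y,t)$, on a line of the foliation with slope at most $M$. So it lies on $\Sigma$, and $\dist(\Phi(y,t),\Sigma) \leq r_{j}e_{j}(y,t)$. If $e_{j}(y,t) > 1/48$, we simply use $\dist(\Phi(y,t),\Sigma) \leq 3r$. In both cases the distance is $\lesssim re_{j}(y,t)$, so
\begin{displaymath}
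\gamma_{\Gamma}(p,r)^{2} \lesssim r^{-3}\int_{\Phi^{-1}(B(p,r))}e_{j}^{2}.
\end{displaymath}
Integrate in $p$ and $r$, and sum over $j$ and the two grids. Fubini's theorem and Proposition \ref{p:strips} give \eqref{goal}. \qed

\subsection{Big pieces and the RGL}
Geometric lemmas with respect to a fixed family of sets pass to big pieces \cite[Part IV, Chapter 1]{DS2}. Our family depends on the ball, so we repeat the argument.

\begin{lemma}\label{l:BP}
A $3$-regular set $E$ with big pieces of sets satisfying the RGL satisfies the RGL.
\end{lemma}

\begin{proof}
Fix $Q_{0} \in \Delta$, let $R := c_{0}\ell(Q_{0})$, and let $E'$ be a big piece in $B := B(p_{Q_{0}},R)$. By Lemma \ref{l:transfer} with $p' = p$, and Fubini's theorem,
\begin{displaymath}
\int_{E \cap E' \cap B}\int_{0}^{R}\gamma_{E}^{2}\,\frac{dr}{r}\,dp \lesssim R^{3} + \int_{E \cap 2B}\int_{\dist(q,E')}^{\infty}\frac{\dist(q,E')^{2}}{r^{3}}\,dr\,dq \lesssim R^{3}.
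\end{displaymath}
Let $a(Q) := \sup_{p \in Q}\gamma_{E}(p,\ell(Q))^{2}$. By \eqref{monotone}, the bound $\gamma_{E} \lesssim 1$ and Chebyshev's inequality, $\sum_{p \in Q \subset Q_{0}}a(Q) \lesssim 1$ for all $p$ in a subset of $Q_{0}$ of measure $\gtrsim \calH^{3}(Q_{0})$. The John--Nirenberg--Str\"omberg lemma \cite[Lemma IV.1.12]{DS2} states that such a bound, for all $Q_{0}$, implies $\sum_{Q \subset Q_{0}}a(Q)\calH^{3}(Q) \lesssim \calH^{3}(Q_{0})$ for all $Q_{0}$. By \eqref{monotone}, this is the RGL.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Theorem \ref{t:suff} gives (a) $\Rightarrow$ (b) and the estimate for $\beta_{\infty}^{4}$. The bound in the WGL follows by Chebyshev's inequality. By \cite[Theorem 1.1]{BHHLN}, a regular set in a metric space which has a corona decomposition by a uniformly regular family of closed sets has big pieces of sets with big pieces of that family. This gives (b) $\Rightarrow$ (c). Finally, (c) $\Rightarrow$ (a) follows from Theorem \ref{main} and two applications of Lemma \ref{l:BP}.
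\end{proof}

\begin{remark}\label{r:sharp}
Let $E_{0} \subset \C$ be $1$-regular, with Euclidean $L^{2}$-based $\beta$-numbers $\beta_{E_{0}}$. Then $E = E_{0} \times \R$ is $3$-regular, and
\begin{displaymath}
\gamma_{E}((z,t),r) \lesssim \beta_{E_{0}}(z,r) \lesssim \gamma_{E}((z,t),Cr).
\end{displaymath}
For the second bound, rotate so that Lemma \ref{l:ruled}(ii) applies, and integrate $|x - \psi|^{2}$ first over $E_{0}$ and then over the parameter $\tau$ of the leaves. Some line $x = P_{\tau}'(y)$ approximates $E_{0}$ at least as well as the average one.

So the planar examples transfer to $\He$. Lacunary Lipschitz graphs show that the power $2$ in Theorem \ref{main} cannot be lowered. The construction in \cite[Section 20]{DS1}, with angles comparable to $j^{-1/2}$, gives a set $E_{0}$ for which $\beta_{E_{0}}^{m}$ is Carleson for all $m > 2$ but not for $m = 2$. On $E$, the functions $\beta_{2}^{m}$ and $\gamma_{E}^{m}$ are then Carleson for all $m > 2$, although (a), and hence (c), fails.
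\end{remark}

\section{The strong geometric lemma in higher codimension}\label{s:high}

We write $\He^{n}$ as the set of points $[x,y,t]$, $x,y \in \R^{n}$, with the product and metric of Section \ref{s:prelim}; now $xy'$ is the inner product. Let $\V \cong \R^{k}$ be spanned by the $x_{1},\ldots,x_{k}$-axes, and let $\W := \{x_{1} = \dots = x_{k} = 0\}$. Points of $\W$ are written as $(\xi,t)$, where $\xi = (x_{k+1},\ldots,x_{n},y)$. Up to a unitary rotation, an \emph{intrinsic $L$-Lipschitz graph of codimension $k$} is the image $\Gamma$ of a map $\Phi(w) = w\cdot\phi(w)$, $\phi \colon \W \to \V$, such that $|v| \leq L\|w\|$ whenever $p$ and $p\cdot w\cdot v$ lie on $\Gamma$, with $w \in \W$ and $v \in \V$.

The graph is $N$-regular, and $\calH^{N}|_{\Gamma}$ is comparable to the image of Lebesgue measure \cite{FS}. The numbers $\beta_{\nu}$ are defined with vertical planes of codimension $k$. Normalization works as before, with $T_{p,r}(\xi,t) = (\xi_{p} + r\xi,\ t_{p} + rx_{p}y + r^{2}t)$. We denote the normalized function by $\phi_{p,r}$. It satisfies $|\phi_{p,r}(w)| \leq L\|w\|$.

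We will estimate separately the oscillation of $\phi$ in $t$ and the oscillation of its gradient. For $k \geq 2$, the products $\phi_{i}\partial_{t}\phi_{j}$ in the intrinsic gradient have no evident meaning as distributions. Their symmetric part does, and by Korn's identity this is enough.

\subsection{Slices}
Let $e \in \R^{k}$ be a unit vector, and let $\bar{e}$ be its copy in the variables $y_{1},\ldots,y_{k}$. For fixed $\xi$, the cone condition shows that $(s,t) \mapsto e\cdot\phi(\xi + s\bar{e},t)$ satisfies \eqref{iLip}. So its intrinsic gradient is bounded by $L$. If $l > k$, the subgroup spanned by the $x_{l},y_{l},t$-axes commutes with $\V$. Hence $\phi$ is $L$-Lipschitz on $\He^{1}$ as a function of $[x_{l},y_{l},t]$. By Fubini's theorem and polarization in $e$, the distributions
\begin{equation}\label{components}
\partial_{y_{i}}\phi_{j} + \partial_{y_{j}}\phi_{i} + \partial_{t}(\phi_{i}\phi_{j}), \qquad \partial_{x_{l}}\phi_{j}, \qquad \partial_{y_{l}}\phi_{j} + \partial_{t}(x_{l}\phi_{j}),
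\end{equation}
with $i,j \leq k < l$, are bounded functions. Let $\mathbf{g}$ be the vector formed by them. By the chain rule, the corresponding vector for $\phi_{p,r}$ is $\mathbf{g}\circ T_{p,r}$.

Fix a large Euclidean cube $\mathbf{K} = [-\Lambda,\Lambda]^{2n-k+1} \subset \W$, and define
\begin{align*}
\alpha(p,r) &:= \int_{\mathbf{K}}\int_{|h| \leq 2\Lambda}|\phi_{p,r}(\xi,t + h) - \phi_{p,r}(\xi,t)|\,dh\,d\xi\,dt,\\
\sigma(p,r) &:= \sup\Big\{\Big|\int(\mathbf{g}\circ T_{p,r})\,\zeta\Big| : \zeta \in C_{c}^{1}(\mathbf{K}),\ \int\zeta = 0,\ |\nabla\zeta| \leq 1\Big\}.
\end{align*}
Let $\vartheta := \alpha + \sigma$. An affine change of variables shows that $\vartheta(p,r) \lesssim \vartheta(q,Cr)$ for $d(p,q) \leq 2r$.

\begin{lemma}\label{l:theta}
With $m$ as in Theorem \ref{main3}, the function $\vartheta^{m}$ is Carleson.
\end{lemma}

\begin{proof}
For $w = (\xi,t)$, let $\omega(w,r) := r^{-3}\int_{|h| \leq r^{2}}|\phi(\xi,t + h) - \phi(\xi,t)|\,dh$. Then $\alpha(p,r)$ is dominated by the mean of $\omega(\cdot,Cr)$ over $\Phi^{-1}(B(p,Cr))$. By Jensen's inequality and normalization, $\alpha^{m}$ is Carleson provided that
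\begin{equation}\label{vertical}
\int_{0}^{1}\int_{\mathbf{K}}\omega(w,r)^{m}\,dw\,\frac{dr}{r} \lesssim 1 \qquad \text{whenever } \phi(0) = 0.
\end{equation}

Let $k < n$. The case $p = q = 2$ of \cite[Theorem 2.1]{LN} states that
\begin{displaymath}
\int_{\R}\int_{\He^{1}}|f(q\cdot[0,0,h]) - f(q)|^{2}\,dq\,\frac{dh}{h^{2}} \lesssim \int_{\He^{1}}|\nabla_{H}f|^{2}
\end{displaymath}
for smooth, and hence for Lipschitz, compactly supported $f$. Apply this to a cutoff of $\phi$ in the variables $[x_{n},y_{n},t]$, and integrate over the other variables. By the Cauchy--Schwarz inequality in $h$, this gives \eqref{vertical} with $m = 2$.

Let $k = n$, and let $u(s,t)$ be the component $\phi_{j}$ as a function of $(y_{j},t)$. Its graph in $\He^{1}$ is intrinsic $L$-Lipschitz. Let $\beta$ be the $\beta_{\infty}$-number of that graph in the ball of radius $Cr$ centered over $(s,t)$. We claim that
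\begin{equation}\label{oscillation}
|u(s,t + h) - u(s,t)| \lesssim r\beta, \qquad |h| \leq r^{2}.
\end{equation}
If $(a_{1},a_{2})$ is the unit normal of an optimal plane, then $|a_{1}|$ times the left side is $\lesssim r\beta$. The point of the graph over $(s + r,t + ru(s,t))$ shows that $|a_{2}| \leq L|a_{1}| + C\beta$. So $|a_{1}| \gtrsim 1$ unless $\beta \gtrsim 1$, and in the latter case \eqref{oscillation} follows from \eqref{iLip}. Now \eqref{vertical} with $m = 4$ follows from Theorem \ref{main} and Proposition \ref{p:four}, applied on each slice.

Since $\sigma \lesssim 1$, it remains to show that $\sigma^{2}$ is Carleson. For each David cube $Q$ of $\Gamma$, choose $p \in Q$, $r \in [\ell(Q)/2,\ell(Q)]$ and $\zeta$ realizing at least half of the supremum of $\sigma$ over these pairs. Set $f_{Q} := r^{-N/2}\zeta\circ T_{p,r}^{-1}$. This function has Lebesgue integral zero. Viewed on $\Gamma$, it is supported in $B(p_{Q},C\ell(Q))$, is bounded by $C\ell(Q)^{-N/2}$, and is $C\ell(Q)^{-1-N/2}$-Lipschitz. Hence
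\begin{displaymath}
|\langle f_{Q},f_{Q'}\rangle| \lesssim (\ell(Q')/\ell(Q))^{1 + N/2}, \qquad \ell(Q') \leq \ell(Q),
\end{displaymath}
and the product vanishes unless $d(p_{Q},p_{Q'}) \lesssim \ell(Q)$. Schur's test with the weights $\ell(Q)^{N/2}$ gives $\sum_{Q}|\langle f,f_{Q}\rangle|^{2} \lesssim \|f\|_{2}^{2}$. Applying this to the restriction of $\mathbf{g}$ to $\Phi^{-1}(B(p_{Q_{0}},C\ell(Q_{0})))$ proves the Carleson estimate on $Q_{0}$.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
Fix a smooth function $\eta$, supported in the unit cube of $\W$, with $\int\eta = 1$ and $\int\xi\eta = 0$. Let $A_{p,r}$ be the $\V$-valued affine function of $\xi$ whose normalization at $(p,r)$ is
\begin{displaymath}
\xi \mapsto \int\phi_{p,r}\,\eta - \sum_{a}\xi_{a}\int\phi_{p,r}\,\partial_{\xi_{a}}\eta.
\end{displaymath}
This formula reproduces affine functions of $\xi$. We claim that
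\begin{equation}\label{affine}
|A_{p,r} - A_{q,s}|(\xi_{q}) \lesssim r\vartheta(p,r), \qquad q \in \Gamma \cap B(p,r),\ r/2 \leq s \leq r.
\end{equation}

Normalize at $(p,r)$. The difference then equals $\int\phi\zeta$, where $\zeta$ annihilates the affine functions of $\xi$, has bounded derivatives of each order, and is supported in $\tfrac{1}{2}\mathbf{K}$ if $\Lambda$ is large. Such a function can be written as
\begin{displaymath}
\zeta = \partial_{t}\zeta_{0} + \sum_{a,b}\partial_{\xi_{a}}\partial_{\xi_{b}}\zeta_{ab},
\end{displaymath}
with $\zeta_{0},\zeta_{ab} \in C_{c}^{\infty}(\mathbf{K})$ bounded in $C^{2}$. To see this, let $\eta_{1}$ be an even bump on $\R$ with integral $1$. Every test function on $\R$ has the form $f = (\int f)\eta_{1} - (\int sf)\eta_{1}' + F''$, with $F$ compactly supported. Apply this in each variable. The resulting terms have the required form, except for those whose coefficients are $\int\zeta$ and $\int\xi_{a}\zeta$, and these vanish.

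For $i,j,j' \leq k$, write $\mathsf{e}_{ij} := \partial_{y_{i}}\phi_{j} + \partial_{y_{j}}\phi_{i}$. Korn's identity reads
\begin{displaymath}
2\partial_{y_{i}}\partial_{y_{j'}}\phi_{j} = \partial_{y_{i}}\mathsf{e}_{j'j} + \partial_{y_{j'}}\mathsf{e}_{ij} - \partial_{y_{j}}\mathsf{e}_{ij'}.
\end{displaymath}
With \eqref{components}, it shows that every $\partial_{\xi_{a}}\partial_{\xi_{b}}\phi_{j}$ is a linear combination of first derivatives of the components of $\mathbf{g}$, of $\partial_{t}(\phi_{i}\phi_{i'})$ and of $\partial_{t}(x_{l}\phi_{i})$. Tested against $\zeta_{ab}$, the terms containing $\mathbf{g}$ are $\lesssim \sigma$. All other terms of $\int\phi\zeta$ have the form $\int f\,\partial_{t}\zeta'$, where $f$ is one of $\phi_{i}$, $\phi_{i}\phi_{i'}$, $x_{l}\phi_{i}$, and $\zeta'$ is bounded in $C^{1}_{c}(\mathbf{K})$. Here we may subtract from $f$ its mean in $t$. Since $\phi$ is bounded on $\mathbf{K}$, these terms are $\lesssim \alpha$. This proves \eqref{affine}.

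As $s \to 0$, $A_{q,s}(\xi_{q})$ tends to the $\V$-component of $q$. Summing \eqref{affine} along $(p,r),(q,r),(q,r/2),\ldots$ therefore gives \eqref{chain}, with $\Pi$ the graph of $A_{p,r}$. Lemmas \ref{l:sum} and \ref{l:theta} now prove the Carleson estimate.

It remains to show that $m$ is optimal. Let $\phi_{0}$ be intrinsic $L$-Lipschitz, with graph $\Gamma_{0} \subset \He^{1}$. If $k < n$, assume that $\phi_{0}$ is independent of $t$. Then $\phi := (\phi_{0}(y_{1},t),0,\ldots,0)$ is intrinsic $L$-Lipschitz, and normalization preserves this form. We claim that $\beta_{1,\Gamma_{0}}(0,1) \lesssim \beta := \beta_{1,\Gamma}(0,C)$ when $0 \in \Gamma$.

A plane $\Pi$ optimal for $\beta$ has a unit normal whose $x_{2},\ldots,x_{k}$-components vanish. This gives an affine function $A_{1}(x_{1},y_{1}) + A_{2}$, with unit gradient and bounded in absolute value by $\dist(\cdot,\Pi)$, where $A_{2}$ is linear in the coordinates of $\xi$ other than $y_{1}$. Integrating over a cube in $\W$ centered at $0$, we get
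\begin{displaymath}
|\nabla A_{2}| + \int_{\Gamma_{0} \cap B(0,1)}|A_{1}| \lesssim \beta.
\end{displaymath}
If $\beta$ is small, then $|\nabla A_{1}| \geq 1/2$ and the claim follows. Otherwise it is trivial. By Fubini's theorem, a Carleson bound for a power of $\beta_{1,\Gamma}$ thus implies one for the same power of $\beta_{1,\Gamma_{0}}$. For $k = n$, there is no uniform bound with a power below $4$ by \cite{CLY2}. For $k < n$, there is none with a power below $2$, as there is none for Lipschitz graphs in the plane. \qed

\end{document}
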